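\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\core}{core}
\newcommand{\ta}{\operatorname{tree-\alpha}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}

\newcounter{clm}
\newcommand{\clm}[1]{\par\medskip\refstepcounter{clm}\noindent(\theclm) \emph{#1}\par\medskip}

\title{Distant neighbours in a hole, induced stars, and tree decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

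\begin{document}

\begin{abstract}
A \emph{$t$-clock} consists of an induced cycle $C$ and a vertex, its center, with two neighbours at distance at least $t$ along $C$. Chudnovsky, Hajebi and Spirkl conjectured that every $t$-clock-free graph of large treewidth contains a large ``basic obstruction'', and proved this for $t=2$. We prove the conjecture for all $t$. More strongly, every graph of sufficiently large tree independence number contains, as an induced subgraph, $K_{t,t}$, a subdivision of the $(t\times t)$-wall, the line graph of such a subdivision, or a $t$-clock whose center has $t$ pairwise non-adjacent neighbours. This also proves the conjecture of Dallard, Krnc, Kwon, Milani\v{c}, Munaro, \v{S}torgel and Wiederrecht that graphs excluding an induced star and a planar induced minor have bounded tree independence number.
\end{abstract}

\maketitle

\section{Introduction}

Graphs are finite and simple. A graph $G$ \emph{contains} $H$ if $H$ is isomorphic to an induced subgraph of $G$, and is \emph{$H$-free} otherwise. We write $\alpha(G)$ and $\omega(G)$ for the largest size of a stable set and of a clique in $G$.

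A \emph{tree decomposition} of $G$ is a family of subsets of $V(G)$, called \emph{bags}, indexed by the nodes of a tree, such that the two ends of each edge share a bag, and the nodes whose bags contain any given vertex form a non-empty subtree. The \emph{treewidth} $\tw(G)$ is the least $k$ such that some tree decomposition has all bags of size at most $k+1$. The \emph{tree independence number} $\ta(G)$, introduced in \cite{DMS,Yolov}, is the least $k$ such that some tree decomposition has no bag containing $k+1$ pairwise non-adjacent vertices. By Ramsey's theorem,
\[
\tw(G)<(\omega(G)+1)^{\ta(G)}. \tag{$*$}
\]
There is no converse: a hereditary class in which treewidth is bounded by a function of $\omega$ may have unbounded tree independence number \cite{CT}.

Let $W_{t\times t}$ be the $(t\times t)$-wall. The \emph{$t$-basic obstructions} are $K_{t+1}$, $K_{t,t}$, the subdivisions of $W_{t\times t}$, and the line graphs of these subdivisions. A class is \emph{clean} if, for every $t$, its members containing no $t$-basic obstruction have bounded treewidth. Graphs of bounded degree form a clean class \cite{Korhonen}. The Pohoata--Davies graphs \cite{Davies,Pohoata} and the layered wheels \cite{ST} show that the class of all graphs does not.

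Both constructions rely on vertices with several neighbours in a \emph{hole}, that is, an induced cycle of length at least four. A \emph{$t$-clock} is a hole $C$ together with a vertex $v\notin C$, the \emph{center}, which has two neighbours at distance at least $t$ along $C$. A $2$-clock is called a \emph{clock}. The class of $1$-clock-free graphs was shown to be clean in \cite{V}, and this was then extended as follows.

\begin{theorem}[Chudnovsky, Hajebi, Spirkl \cite{XIV}]\label{thm:old}
Clock-free graphs form a clean class.
\end{theorem}

\begin{conjecture}[Chudnovsky, Hajebi, Spirkl \cite{XIV}]\label{conj:clock}
For every $t\in\NN$, the $t$-clock-free graphs form a clean class.
\end{conjecture}

A second conjecture asks for the analogue of the bounded degree theorem for the tree independence number.

\begin{conjecture}[Dallard, Krnc, Kwon, Milani\v{c}, Munaro, \v{S}torgel, Wiederrecht \cite{DKKMMSW}]\label{conj:star}
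For every $d\in\NN$ and every planar graph $H$, the $K_{1,d}$-free graphs with no induced minor isomorphic to $H$ have bounded tree independence number.
\end{conjecture}

This is known for particular graphs $H$, such as wheels \cite{CHMW} and forests \cite{HJ}. For general $H$, the best bound we are aware of is polylogarithmic in the number of vertices \cite{CCPR}.

Our main result implies both conjectures.

\begin{theorem}\label{thm:main}
For every $t\in\NN$, there exists $c\in\NN$ such that every graph $G$ with $\ta(G)>c$ contains one of the following:
\begin{enumerate}[\rm(a)]
\item $K_{t,t}$;
\item a subdivision of $W_{t\times t}$, or the line graph of such a subdivision; or
\item a $t$-clock whose center has $t$ pairwise non-adjacent neighbours in $G$.
\end{enumerate}
\end{theorem}

Applying this with $\max\{s,t\}$ in place of $t$, and using $(*)$, we obtain a polynomial form of Conjecture~\ref{conj:clock}.

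\begin{corollary}\label{cor:clock}
For all $s,t\in\NN$, there exists $c\in\NN$ with the following property. If a $t$-clock-free graph $G$ contains no $K_{s,s}$, no subdivision of $W_{s\times s}$ and no line graph of such a subdivision, then $\ta(G)\le c$ and $\tw(G)<(\omega(G)+1)^c$. In particular, Conjecture~\ref{conj:clock} holds.
\end{corollary}

For $t\ge d$, a $K_{1,d}$-free graph satisfies neither (a) nor (c). Moreover, if $H$ is planar and $t$ is large, then every graph in (b) has $H$ as an induced minor. Hence:

\begin{corollary}\label{cor:star}
Conjecture~\ref{conj:star} holds.
\end{corollary}

The graphs in (a) and (b) have tree independence number tending to infinity with $t$. Thus Corollary~\ref{cor:clock} determines exactly which hereditary classes of $t$-clock-free graphs have bounded tree independence number. In (c), one cannot demand a third neighbour in the hole, since the Pohoata--Davies graphs have no hole with such a vertex. The exponent in Corollary~\ref{cor:clock} must grow when $s=t$ grows. Indeed, graphs with $\alpha<t$ satisfy the hypothesis for large $t$, and they can have $\omega^{(t+1)/2-o(1)}$ vertices \cite{Spencer}, and hence treewidth of that order. For clocks we obtain a linear bound (Corollary~\ref{cor:linear}).

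The proof has two independent parts. Sections~\ref{sec:small}--\ref{sec:robust} show that a cutset dominated by few vertices can be traded for a cutset of small stability number. For clock-free graphs, the corresponding fact is that star cutsets yield clique cutsets \cite{V}. Section~\ref{sec:layers} shows that if there is no dominated balanced separator, then large cliques can be removed while keeping the treewidth large. In Section~\ref{sec:final} we reduce further to bounded degree. A reader interested only in Corollary~\ref{cor:star} may skip Sections~\ref{sec:small}--\ref{sec:cutsets}, because Theorem~\ref{thm:robust} is immediate from Lemma~\ref{lem:sep-ta} for $K_{1,d}$-free graphs. We credit the ideas taken from earlier work where they are used.

\section{Definitions}\label{sec:defs}

We identify vertex sets with the subgraphs they induce, and write $G\setminus X$ for the result of deleting $X$. The set of vertices outside $X$ with a neighbour in $X$ is $N(X)$, and $N[X]=X\cup N(X)$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them; otherwise they \emph{touch}. A graph has a \emph{$K_{h,h}$ induced minor} if it has $2h$ disjoint connected sets, in two groups of $h$, such that two of the sets touch exactly when they are in different groups.

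All \emph{paths} are induced. The \emph{length} of a path $P$ is its number of edges, and $P^*$ is $P$ without its ends. A set $X$ \emph{separates} $Y$ from $Z$ if it is disjoint from $Y\cup Z$ and meets every path from $Y$ to $Z$.

Suppose that two paths $p_0p_1\cdots$ and $p'_0p'_1\cdots$ touch, with $p_0\neq p'_0$. Choose $i+j$ minimum such that $p_i$ and $p'_j$ are equal or adjacent. By minimality they are adjacent, and $p_0\cdots p_ip'_j\cdots p'_0$ is a path. We fix one such choice for each pair of paths and call the result their \emph{join}. If the first $r$ vertices of one path are anticomplete to the first $r$ vertices of the other, then $i\ge r$ or $j\ge r$.

A \emph{weight function} on $G$ is a map $w:V(G)\to[0,1]$ with total sum $1$. A set $R$ is a \emph{balanced separator} if every component of $G\setminus R$ has weight at most $1/2$. Otherwise, we write $D(R)$ for the unique component of weight more than $1/2$. Note that $D(R')\subseteq D(R)$ if $R\subseteq R'$ and $R'$ is not a balanced separator. We call $w$ \emph{$k$-robust} if no set $N[Z]$ with $|Z|\le k$ is a balanced separator.

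\begin{lemma}[Chudnovsky, Gartland, Hajebi, Lokshtanov, Spirkl \cite{CGHLS}; see also \cite{CHT}]\label{lem:sep-ta}
If, for every weight function, $G$ has a balanced separator $R$ with $\alpha(R)\le s$, then $\ta(G)\le 5s$.
\end{lemma}

For a partition $\PP$ of $V(G)$ into connected sets, $G/\PP$ is obtained by contracting each part to a vertex. A graph of treewidth less than $g$ has a balanced separator of size at most $g$ for every weight function \cite{Cygan}. Applied to $G/\PP$, this gives:

\begin{lemma}\label{lem:quotient}
If $\tw(G/\PP)<g$, then for every weight function on $G$, some union of at most $g$ parts of $\PP$ is a balanced separator.
\end{lemma}

\section{Complete bipartite induced minors}\label{sec:tame}

An \emph{$(s,l)$-constellation} consists of a stable set $S$ of size $s$ and $l$ pairwise anticomplete paths disjoint from $S$, such that each vertex of $S$ has a neighbour in each path. It is \emph{$d$-ample} if it has no path of length at most $d+1$ between two vertices of $S$. We need the following consequence of \cite[Theorem 2.3]{XVI}.

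\begin{theorem}[Chudnovsky, Hajebi, Spirkl \cite{XVI}]\label{thm:constellation}
For all $d,l,r,s\in\NN$, there exists $h\in\NN$ such that every graph with a $K_{h,h}$ induced minor contains $K_{r,r}$, a subdivision of $W_{r\times r}$, the line graph of such a subdivision, or a $d$-ample $(s,l)$-constellation.
\end{theorem}

\begin{lemma}\label{lem:noKhh}
For every $t\ge3$, there exists $h\ge 2$ such that every graph with a $K_{h,h}$ induced minor satisfies one of the outcomes of Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:constellation}, we may assume that the graph contains a $t$-ample $(3,t+1)$-constellation, with stable set $S$. In each of its paths, take a minimal subpath containing a neighbour of every vertex of $S$. By ampleness, neighbours of distinct vertices of $S$ are at distance at least $t$ along this subpath. By minimality, each of its two ends is the only neighbour in it of some vertex of $S$. Call the remaining vertex of $S$ the \emph{middle} vertex of the subpath.

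Since $t+1\geq4$, two subpaths have the same middle vertex $y$. Together with $S\setminus\{y\}$ they form a hole, and the neighbours of $y$ in one subpath are at distance at least $t$ along the hole from those in the other. Also, $y$ has $t+1$ pairwise non-adjacent neighbours. So (c) holds.
\end{proof}

It suffices to prove Theorem~\ref{thm:main} for $t\geq3$. \textbf{From now on, we fix $t\ge3$ and $h$ as in Lemma~\ref{lem:noKhh}; all constants may depend on $t$ and $h$.} We call a graph \emph{tame} if it has no $K_{h,h}$ induced minor, and no center of a $t$-clock in it has $t$ pairwise non-adjacent neighbours. Induced subgraphs of tame graphs are tame. By Lemma~\ref{lem:noKhh}, it remains to prove:

\begin{theorem}\label{thm:tame}
There exists $c\in\NN$ such that every tame graph $G$ with $\ta(G)>c$ contains a subdivision of $W_{t\times t}$ or the line graph of such a subdivision.
\end{theorem}

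We end this section with an observation that will be used twice.

\begin{lemma}\label{lem:fan}
Let $Q$ be a path in a tame graph, and suppose that some vertex $v$ has at least $2t$ neighbours in $Q$. Then no connected set disjoint from $N[Q^*]$ contains a neighbour of each end of $Q$.
\end{lemma}

\begin{proof}
Otherwise $Q$ is contained in a hole $C$, and $v\notin C$ as $2t>2$. Let $v_1,\dots,v_{2t}$ be neighbours of $v$, in order along $Q$. Then $v_1$ and $v_{t+1}$ are at distance at least $t$ along $C$, and $\{v_1,v_3,\dots,v_{2t-1}\}$ is stable. This contradicts tameness.
\end{proof}

\section{Packing small sets}\label{sec:small}

This section collects three facts about sets of bounded size. The last two are close to tools developed by Hajebi and Spirkl \cite{HS} for classes with finitely many excluded graphs. We give short proofs, since we also need the probabilistic statement behind them.

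A random subset $F$ of $V(G)$ is \emph{$M$-diffuse} if $\Pr[F\cap K\ne\emptyset]\le 1/M$ for every $K\subseteq V(G)$ with $\alpha(K)\le M$. Conditioning an $M$-diffuse set on an event of probability at least $p$ gives a $pM$-diffuse set.

\begin{lemma}\label{lem:diffuse}
For all $r\in\NN$ and $\eta\in(0,1]$, there exists $M\in\NN$ with the following property. If $F,F'$ are independent $M$-diffuse random sets of size at most $r$ in a $K_{h,h}$-free graph, then they touch with probability less than $\eta$.
\end{lemma}

\begin{proof}
Let $\delta=\eta/(2r)$ and $m=\lceil rh/\delta\rceil$, and choose $M>\max\{2/\eta,\,m+h\binom mh\}$. Let $Y$ be the set of vertices which $F$ touches with probability at least $\delta$.

Suppose that $Y$ contains a stable set $I$ of size $m$. Let $K$ consist of $I$ and all vertices with at least $h$ neighbours in $I$. The common neighbours of $h$ vertices of $I$ have stability number less than $h$, so $\alpha(K)\le M$. If $F$ misses $K$, then it touches at most $r(h-1)$ vertices of $I$. Taking expectations gives $\delta m\le r(h-1)+m/M<rh$, a contradiction.

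Thus $\alpha(Y)<M$, and $F'$ meets $Y$ with probability less than $\eta/2$. Given that $F'$ misses $Y$, the probability that $F$ touches it is at most $r\delta=\eta/2$.
\end{proof}

\begin{lemma}\label{lem:EP}
For all $n,r\in\NN$, there exists $s\in\NN$ with the following property. Let $\FF$ be a family of non-empty sets of size at most $r$ in a $K_{h,h}$-free graph. Then either $n$ members of $\FF$ are pairwise anticomplete, or some $R\subseteq\bigcup\FF$ with $\alpha(R)\le s$ meets every member of $\FF$.
\end{lemma}

\begin{proof}
We may assume that $\FF\ne\emptyset$. Take $M$ from Lemma~\ref{lem:diffuse} with $\eta=1/n^2$. If some random member of $\FF$ is $M$-diffuse, then $n$ independent copies of it are pairwise anticomplete with positive probability. Otherwise, by the minimax theorem, there is a random set $K$ with $\alpha(K)\le M$ which meets each member of $\FF$ with probability at least $1/M$. Let $R$ be the set of all $v\in\bigcup\FF$ with $\Pr[v\in K]\ge1/(rM)$. Then $R$ meets every member of $\FF$. For a stable set $I\subseteq R$ we have $|I|/(rM)\le\mathbb E|I\cap K|\le M$, so $s=rM^2$ works.
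\end{proof}

\begin{lemma}\label{lem:scatter}
For all $n,L\in\NN$, there exist $m,s\in\NN$ with the following property. Let $I$ be a stable set of size $m$ in a tame graph $G$. Then there are $I'\subseteq I$ with $|I'|=n$ and $R\subseteq V(G)\setminus I'$ with $\alpha(R)\le s$ such that the vertices of $I'$ are pairwise at distance more than $L$ in $G\setminus R$.
\end{lemma}

\begin{proof}
Take $s_0$ from Lemma~\ref{lem:EP}, for $h$ anticomplete sets of size at most $hL$. Call a path \emph{short} if it has length at most $L$ and its interior is disjoint from $I$. Call a pair $u,v\in I$ \emph{loose} if some $R_{uv}\subseteq V(G)\setminus I$ with $\alpha(R_{uv})\le s_0$ meets all short paths from $u$ to $v$.

If all pairs in some $n$-subset $I'$ of $I$ are loose, let $R$ be the union of $I\setminus I'$ and the corresponding sets $R_{uv}$; this has the required properties with $s=m+n^2s_0$. So by Ramsey's theorem, for $m$ large, we may assume that there are disjoint $U,U'\subseteq I$ with $|U|=h$ and $|U'|=s_0+1$ such that no pair in $U\cup U'$ is loose.

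Let $\FF$ consist of all connected sets of size at most $hL$ which are disjoint from $U$ and contain a neighbour of every vertex of $U$. As $G$ is tame, no $h$ members of $\FF$ are pairwise anticomplete. So some $R$ with $\alpha(R)\le s_0$ meets every member of $\FF$. Choose $v\in U'\setminus R$. For each $u\in U$, there is a short path from $u$ to $v$ whose interior misses $R$. The union of these paths, with $U$ removed, is a member of $\FF$ disjoint from $R$, a contradiction.
\end{proof}

\section{Fractional cutsets}\label{sec:fractional}

A set $S\subseteq V(H)$ is \emph{narrow} in $H$ if no hole of $H$ has two vertices of $S$ at distance at least $t$ along it. For instance, if $z$ is not the center of a $t$-clock in $G$, then $N(z)$ is narrow in $G\setminus\{z\}$. In this section we turn a narrow cutset into a fractional cutset of bounded stability number. Linear programs of this kind were studied by Chudnovsky, Ajaykrishnan and Lokshtanov \cite{CAL}.

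Let $H$ be a connected graph, let $a,b\in V(H)$, and let $\ell:V(H)\to[0,\infty)$. Write $\ell(X)=\sum_{v\in X}\ell(v)$. Let $d(v)$ be the minimum of $\ell(P)$ over all paths $P$ from $a$ to $v$, and let
\[
J(v)=[\,d(v)-\ell(v),\ d(v)\,].
\]
If $u,v$ are adjacent, then $d(v)-\ell(v)\le d(u)$ and vice versa. Thus \emph{adjacent vertices have intersecting intervals}. A \emph{geodesic} is a path $P$ from $a$ to $b$ with $\ell(P)=d(b)$. The intervals of its vertices, taken in order, tile $[0,d(b)]$. The word ``distance'' will always refer to the number of edges, and not to $\ell$.

We call $\ell$ a \emph{$\kappa$-cut} between $a$ and $b$ if $\ell(a)=\ell(b)=0$, every path $P$ from $a$ to $b$ has $\ell(P)\ge1$, and every stable set $I$ has $\ell(I)\le\kappa$.

\begin{theorem}\label{thm:fractional}
There exists $\kappa\in\NN$ with the following property. Let $H$ be a connected $K_{h,h}$-free graph, and let $S$ be a narrow set which separates $a$ from $b$, where $a$ and $b$ are at distance more than $5t$ from $S$. Then there is a $\kappa$-cut between $a$ and $b$.
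\end{theorem}

\begin{proof}
Choose $M$ so that $M/32$ satisfies Lemma~\ref{lem:diffuse} with $r=9t$ and $\eta=1/2$. Let $\kappa=2M^2$ and $\varepsilon=1/(2M|V(H)|)$.

Consider the zero-sum game in which one player picks a path $P$ from $a$ to $b$, the other picks $K\subseteq V(H)\setminus\{a,b\}$ with $\alpha(K)\le M$, and the first pays the second $|P\cap K|+\varepsilon|P|$. Let $\gamma$ be its value, and let $\mathbf P$ and $\mathbf K$ be optimal random choices. Put $\lambda(v)=\Pr[v\in\mathbf K]$ and $\ell(v)=\lambda(v)+\varepsilon$. Every path $P$ from $a$ to $b$ satisfies $\ell(P)\ge\gamma$, and every value of $\mathbf P$ gives equality. If $\gamma>1/M$, then $2M\lambda$ is a $\kappa$-cut. So we assume that $\gamma\le1/M$, and aim for a contradiction. Now $\mathbf P$ is a random geodesic for the positive function $\ell$, and $\mathbf P\setminus\{a,b\}$ is $M$-diffuse.

Let $\tau\in(0,d(b))$ be \emph{generic}, meaning that it is not an endpoint of any interval $J(v)$. A vertex is in the \emph{past} or in the \emph{future} if its interval lies before or after $\tau$, respectively. The past is anticomplete to the future. Each geodesic $P$ has exactly one vertex $x(P)$ whose interval contains $\tau$. Let $P^-$ and $P^+$ be the subpaths of $P$ from $x(P)$ to $a$ and from $x(P)$ to $b$. Apart from $x(P)$, they lie in the past and in the future, respectively. Let $\head(P)$ be the set of vertices of $P$ at distance less than $3t$ from $x(P)$ along $P$. We call $P$ \emph{shallow} if one of the first $t$ vertices of $P^-$ is in $S$. For geodesics $P,P'$ with $x(P)\neq x(P')$, we say that $P'$ \emph{covers} $P$ if the join of $P^-$ and $P'^-$ uses more than $3t$ initial vertices of $P^-$.

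Two sets are \emph{apart} if they become anticomplete when $a$ and $b$ are removed from them. If $X,Y$ are apart, then no vertex of $X$ at distance at most $4t$ from $S$ touches $Y$, because such a vertex touches neither $a$ nor $b$.

\clm{\label{c:cover}Let $P,P'$ be geodesics whose heads are apart, where $P$ is shallow, and write $P^-=p_0p_1\cdots$. Then one of $P,P'$ covers the other. If $P'$ covers $P$, then the subpath of the join of $P^-$ and $P'^-$ from $p_{2t}$ to $x(P')$ is disjoint from $S$ and has length more than $t$.}

Every vertex of $\head(P)$ is at distance at most $4t$ from $S$, so the two heads are anticomplete. Hence one of $P,P'$ covers the other, and the join of $P^+$ and $P'^+$ has length more than $3t$. The two joins form a hole. Suppose that $P'$ covers $P$, and choose $p_i\in S$ with $i<t$. The subpath in question contains $p_{2t},\dots,p_{3t}$ and $x(P')$. Each of its vertices is at distance more than $t$ from $p_i$ along the hole, and so is not in $S$. This proves \eqref{c:cover}.

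\clm{\label{c:rare}For every generic $\tau$, we have $\Pr[x(\mathbf P)\in S]<1/4$.}

Otherwise, take two independent copies of $\mathbf P$ conditioned on $x(\mathbf P)\in S$. By Lemma~\ref{lem:diffuse}, for some outcome $P,P'$ their heads are apart. Both are shallow, and we may assume that $P'$ covers $P$. Then \eqref{c:cover} gives $x(P')\notin S$, a contradiction. This proves \eqref{c:rare}.

\medskip
Let $A$ be the component of $H\setminus S$ containing $a$. Let $E_1$ be the event that $x(\mathbf P)\in A$, and let $E_2$ be the event that $x(\mathbf P)\notin A\cup S$.

\clm{\label{c:time}For some generic $\tau$, both $E_1$ and $E_2$ have probability more than $1/4$.}

The generic values form finitely many open intervals, and $x(\mathbf P)$ is constant on each. It equals $a$ on the first and $b$ on the last. From one interval to the next, it stays fixed or advances one step along $\mathbf P$; in particular, when it leaves $A$, it enters $S$. Take $\tau$ in the first interval with $\Pr[E_1]\le1/2$. By \eqref{c:rare}, $\Pr[E_1]>1/2-1/4$ and $\Pr[E_2]>1-1/2-1/4$. This proves \eqref{c:time}.

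\medskip
Fix such a $\tau$. A \emph{ray} is a path $Q$ whose first vertex is $x(P)$ for some geodesic $P$, whose other vertices are in the past, and which has no vertex of $S$ among its first $t$ vertices. (A ray may have fewer than $t$ vertices.) Let $\core(Q)$ consist of the first $t$ vertices of $Q$ and, if $Q$ meets $S$, the vertices at distance less than $t$ along $Q$ from its first vertex in $S$.

\clm{\label{c:rays}If $Q_1,Q_2$ are rays, exactly one of which starts in $A$, and their cores are apart, then $Q_1$ and $Q_2$ do not touch.}

Suppose that they touch, and let $W$ be their join. The ends of $W$ lie in different components of $H\setminus S$. So we may assume, by symmetry, that the initial segment of $Q_1$ in $W$ contains the first vertex $y$ of $Q_1$ in $S$. The distance along $W$ from $y$ to the start of $Q_1$ is at least $t$. So is the distance from $y$ to the start of $Q_2$; for otherwise, the edge of $W$ between the two initial segments would join $\core(Q_2)$ to a vertex of $\core(Q_1)$ at distance less than $t$ from $S$.

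Let $Q_1,Q_2$ start at $x(P_1),x(P_2)$, and let $W'$ be the join of $P_1^+$ and $P_2^+$. Then $W\cup W'$ is a hole. The path $W'$ also contains a vertex of $S$, and this vertex is at distance more than $t$ from $y$ along the hole. This contradicts that $S$ is narrow, and proves \eqref{c:rays}.

\medskip
Independently for $i=1,2$, we now choose a random geodesic $P_i$ and a random ray $Q_i$.
\begin{itemize}
\item If the event ``$E_i$ holds and $\mathbf P$ is not shallow'' has probability at least $1/8$, let $P_i$ be a copy of $\mathbf P$ conditioned on it, and let $Q_i=P_i^-$.
\item Otherwise, the event ``$E_i$ holds and $\mathbf P$ is shallow'' has probability at least $1/8$. Take two independent copies of $\mathbf P$ conditioned on it, and condition further on their heads being apart. By Lemma~\ref{lem:diffuse}, this last event has probability at least $1/2$. Name the two geodesics $P_i,P_i'$ so that $P_i'$ covers $P_i$. Let $Q_i$ be the join of $P_i'^-$ and $P_i^-$, starting at $x(P_i')$, with its last vertex $x(P_i)$ removed. By \eqref{c:cover}, $Q_i$ is a ray.
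\end{itemize}
In both cases, $F_i=(\head(P_i)\cup\core(Q_i))\setminus\{a,b\}$ has at most $9t$ vertices and is $(M/32)$-diffuse. By Lemma~\ref{lem:diffuse}, we may fix an outcome in which $F_1$ and $F_2$ are anticomplete.

If neither $P_1$ nor $P_2$ is shallow, then $Q_1$ and $Q_2$ both contain $a$, contrary to \eqref{c:rays}. Next, if $P_i$ is shallow, then $P_{3-i}$ does not cover it. Indeed, otherwise two applications of \eqref{c:cover} would put $x(P_{3-i})$ and $x(P_i')$ in the same component of $H\setminus S$, whereas exactly one of them is in $A$.

By \eqref{c:cover}, it follows that exactly one of the two geodesics is shallow, say $P_i$. Since $P_{3-i}$ does not cover $P_i$, the ray $Q_{3-i}=P_{3-i}^-$ touches one of the first $3t$ vertices of $P_i^-$. So it touches either the ray $Q_i$ or the one-vertex ray $\{x(P_i)\}$. Both alternatives contradict \eqref{c:rays}.
\end{proof}

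\section{Cutsets of small stability number}\label{sec:cutsets}

Our next goal is to round the fractional cutset. We begin with a case that can be handled directly. Given anticomplete connected sets $\Pi,\Phi$ in $G$, a \emph{crossing} is a path in $G\setminus(\Pi\cup\Phi)$ whose first vertex is its only vertex with a neighbour in $\Pi$, and whose last vertex is its only vertex with a neighbour in $\Phi$. A set disjoint from $\Pi\cup\Phi$ separates $\Pi$ from $\Phi$ if and only if it meets every crossing.

\begin{lemma}\label{lem:crossing}
For all $k,q\in\NN$, there exists $s\in\NN$ with the following property. Let $G$ be tame, and let $\Pi,\Phi$ be non-empty connected sets. Let $Z$ be a set of at most $k$ vertices, at distance more than $t+2$ from $\Pi\cup\Phi$, such that $N[Z]$ separates $\Pi$ from $\Phi$. If no vertex of $Z$ has more than $q$ neighbours in any crossing, then some $R$ with $\alpha(R)\le s$ separates $\Pi$ from $\Phi$.
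\end{lemma}

\begin{proof}
Take $s_0$ from Lemma~\ref{lem:EP}, for $k+1$ anticomplete sets of size at most $2t$. Let $R_0$ be the union of $Z$ and all sets $N(z)$ with $z\in Z$ and $\alpha(N(z))<t$. Let $S_0=N[Z]\setminus R_0$. Then $\alpha(R_0)\le kt$, and every vertex of $S_0$ has a neighbour in $Z$ which is not the center of a $t$-clock.

We construct $R_0\subseteq R_1\subseteq\cdots$ and $S_0\supseteq S_1\supseteq\cdots$, all disjoint from $\Pi\cup\Phi$, such that:
\begin{itemize}
\item $\alpha(R_j)\le kt+js_0$; and
\item every crossing in $G\setminus R_j$ has at least one and at most $kq-j$ vertices in $S_j$.
\end{itemize}
These hold for $j=0$. For $j=kq$ they say that $R_j$ meets every crossing, as desired.

Suppose that $R_j,S_j$ are defined. Let $A,B$ be the components of $G\setminus(R_j\cup S_j)$ containing $\Pi,\Phi$, and fix $a\in\Pi$ and $b\in\Phi$. Consider all choices of a vertex $x\in S_j\setminus R_j$, a path from $x$ to $a$ in $A\cup\{x\}$, and a path from $x$ to $b$ in $B\cup\{x\}$. For each choice, put the union of the first $t$ vertices of the two paths into a family $\FF$. Every member of $\FF$ is disjoint from $\Pi\cup\Phi$.

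Suppose that $k+1$ members of $\FF$ are pairwise anticomplete. Then two of them come from vertices $x,x'$ with a common neighbour $z\in Z$ which is not the center of a $t$-clock. The join of the two paths to $a$ and the join of the two paths to $b$ both have length more than $t$. They form a hole through $x$ and $x'$, and so $z$ is the center of a $t$-clock, a contradiction.

So some $R\subseteq\bigcup\FF$ with $\alpha(R)\le s_0$ meets every member of $\FF$. Let $R_{j+1}=R_j\cup R$. Let $A'$ be the component of $A\setminus R$ containing $\Pi$, and let $S_{j+1}=N(A')\setminus R_{j+1}\subseteq S_j$. Every crossing $Q$ in $G\setminus R_{j+1}$ meets $S_{j+1}$. Let $x$ be the last vertex of $Q$ in $S_j$. There is a path from $x$ to $b$ in $(B\setminus R)\cup\{x\}$. If $x\in S_{j+1}$, then there is also a path from $x$ to $a$ in $A'\cup\{x\}$, giving a member of $\FF$ disjoint from $R$. So $x\notin S_{j+1}$, and $Q$ has fewer vertices in $S_{j+1}$ than in $S_j$. This completes the construction.
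\end{proof}

\begin{theorem}\label{thm:rounding}
For every $\kappa\in\NN$, there exists $s\in\NN$ with the following property. If a connected tame graph $G$ has a $\kappa$-cut between $a$ and $b$, then some $R$ with $\alpha(R)\le s$ separates $a$ from $b$.
\end{theorem}

\begin{proof}
Let $\ell$ be a $\kappa$-cut. Decreasing its values one at a time, we may assume that every vertex $v$ with $\ell(v)>0$ lies on a path $P$ from $a$ to $b$ with $\ell(P)=1$. In particular $d(b)=1$, and $J(v)\subseteq[0,1]$ whenever $\ell(v)>0$.

For $\tau\in(0,1)$, let $T(\tau)$ be the set of vertices $v$ with $\ell(v)>0$ and $\tau\in J(v)$. A path starting at a vertex with $d<\tau$ and ending at a vertex with $d\ge\tau$ meets $T(\tau)$, namely at its first vertex with $d\ge\tau$. So $T(\tau)$ separates $a$ from $b$, and we may assume that $\alpha(T(\tau))\ge16h$ for all $\tau\in(0,1)$.

For $\rho>0$, let $L(\tau,\rho)$ be the set of vertices $v$ such that $\ell(v)\ge\rho$ and $J(v)$ meets $[\tau-\rho,\tau+\rho]$.

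\clm{\label{c:window}There exist $\tau$ and $\rho$ such that $\alpha(L(\tau,\rho))\ge16h>\alpha(L(\tau,2\rho))$, and every stable set $I$ of vertices with intervals contained in $[\tau-4\rho,\tau+4\rho]$ satisfies $\ell(I)\le40\kappa\rho$.}

Let $\rho_0$ be the least positive value of $\ell$. Then $T(\tau)\subseteq L(\tau,\rho_0)$, while $L(\tau,\rho)$ is empty for $\rho>\kappa$. By repeated doubling, each $\tau\in(0,1)$ has a value $\rho(\tau)\in[\rho_0,\kappa]$ satisfying the first condition. The intervals $[\tau-4\rho(\tau),\tau+4\rho(\tau)]$ cover $(0,1)$. By the Vitali covering lemma, some finitely many of them are pairwise disjoint and have total length at least $1/5$. For these, the values $\rho(\tau)$ sum to at least $1/40$. If the second condition failed for each of them, then the union of the offending stable sets would be a stable set $I$ with $\ell(I)>\kappa$. This proves \eqref{c:window}.

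\medskip
Fix such $\tau$ and $\rho$, and let $\theta=1/(12(t+3))$. Let $X$ be the set of vertices $v$ such that $\ell(v)\ge\theta\rho$ and $J(v)$ meets $[\tau-2\rho,\tau+2\rho]$. Each vertex of $X\setminus L(\tau,2\rho)$ has its interval in $[\tau-4\rho,\tau+4\rho]$, so \eqref{c:window} gives
\[
\alpha(X)\le16h+40\kappa/\theta .
\]

Divide $[\tau-2\rho,\tau+2\rho]$ into $16$ intervals of length $\rho/4$. For $u\in L(\tau,\rho)$, the interval $J(u)$ contains a subinterval of $[\tau-2\rho,\tau+2\rho]$ of length $\rho$, and so contains one of the $16$ intervals in its interior. Hence one of them, say $[\sigma,\sigma']$, lies in the interior of $J(u)$ for all $u$ in some stable set $U\subseteq L(\tau,\rho)$ of size $h$.

Let $\Pi$ be the set of vertices $v$ with $d(v)<\sigma$. Let $\Phi$ be the set of vertices having a path $P$ to $b$ with $\ell(P)<1-\sigma'$. These sets are connected, and contain $a$ and $b$ respectively. The intervals of vertices in $\Pi$ lie before $\sigma$. Since $d(b)=1$, the intervals of vertices in $\Phi$ lie after $\sigma'$. Each $u\in U$ lies on a geodesic, and its two neighbours on that geodesic belong to $\Pi$ and $\Phi$. Let $X'=X\setminus(\Pi\cup\Phi)$ and $G'=G\setminus X'$. Note that $U\subseteq X'$.

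\clm{\label{c:dom}There is a set $Z\subseteq V(G')$ with $|Z|\le1440\kappa$, at distance more than $t+2$ from $\Pi\cup\Phi$ in $G'$, such that $N_{G'}[Z]$ separates $\Pi$ from $\Phi$ in $G'$.}

Every vertex $v$ of $G'$ whose interval meets $[\sigma,\sigma']$ has $\ell(v)<\theta\rho$. Let $J_0$ be the middle third of $[\sigma,\sigma']$, which has length $\rho/12$. Let $Y$ be the set of vertices $v$ of $G'$ such that $\ell(v)>0$ and $J(v)$ meets $J_0$. The intervals along a path in $G'$ from $Y$ to $\Pi\cup\Phi$ cover one of the outer thirds of $[\sigma,\sigma']$. So such a path has more than $1/(12\theta)=t+3$ vertices.

Choose a maximal stable set $I\subseteq Y$ greedily, in decreasing order of $\ell$. For $v\in I$, let $J'(v)$ have the same midpoint as $J(v)$ and three times its length. Each $y\in Y$ is equal or adjacent to some $v\in I$ with $\ell(v)\ge\ell(y)$, and then $J(y)\subseteq J'(v)$. By \eqref{c:window}, the intervals $J'(v)$ have total length at most $120\kappa\rho$. So for some $\tau'\in J_0$, the set $Z=\{v\in I:\tau'\in J'(v)\}$ has size at most $1440\kappa$. Every path from $\Pi$ to $\Phi$ in $G'$ meets $T(\tau')\setminus X'$, which is contained in $N_{G'}[Z]$. This proves \eqref{c:dom}.

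\medskip
Suppose that some $z\in Z$ has more than $h(2t+1)$ neighbours in a crossing $Q$ of $G'$. Then $Q$ has pairwise anticomplete subpaths $Q_1,\dots,Q_h$, each containing $2t$ neighbours of $z$. For $u\in U$ and $i\le h$, the set $\Pi\cup\Phi\cup\{u\}\cup(Q\setminus Q_i)$ is connected and contains a neighbour of each end of $Q_i$. None of its vertices other than $u$ is in $N[Q_i^*]$. By Lemma~\ref{lem:fan}, $u$ has a neighbour in $Q_i$. But then $U$ and $Q_1,\dots,Q_h$ form a $K_{h,h}$ induced minor, a contradiction.

Therefore Lemma~\ref{lem:crossing} applies to $G'$, with $k=1440\kappa$ and $q=h(2t+1)$. The union of $X'$ and the set it provides separates $a$ from $b$ in $G$, and its stability number is bounded in terms of $\kappa$.
\end{proof}

Combining the last two theorems, we obtain:

\begin{theorem}\label{thm:cutset}
For every $k\ge0$, there exists $s\in\NN$ with the following property. Let $G$ be tame, and let $Z$ be a set of at most $k$ vertices such that $N[Z]$ separates $a$ from $b$, where $a$ and $b$ are at distance more than $5t+1$ from $Z$. Then some $R$ with $\alpha(R)\le s$ separates $a$ from $b$.
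\end{theorem}

\begin{proof}
We use induction on $k$; the case $Z=\emptyset$ is trivial. Let $z\in Z$ and $Z'=Z\setminus\{z\}$. Let $H$ be the component of $G\setminus(N[Z']\cup\{z\})$ containing $a$, and let $S=N(z)\cap H$.

If $b\notin H$, let $R'=\emptyset$. Otherwise, $S$ separates $a$ from $b$ in $H$. If $\alpha(S)<t$, let $R'=S$. If $\alpha(S)\ge t$, then $z$ is not the center of a $t$-clock, so $S$ is narrow in $H$. In this case, Theorems~\ref{thm:fractional} and~\ref{thm:rounding} give a set $R'\subseteq H$, of stability number bounded by a constant, which separates $a$ from $b$ in $H$.

In all cases, $N_{G'}[Z']$ separates $a$ from $b$ in $G'=G\setminus(R'\cup\{z\})$. Apply induction to $G'$ and $Z'$, and add $R'\cup\{z\}$ to the resulting set.
\end{proof}

\section{Dominated balanced separators}\label{sec:robust}

We now pass from cutsets between two vertices to balanced separators. The scheme follows Chudnovsky, Hajebi, Lokshtanov and Spirkl \cite{CHLS}. Lemma~\ref{lem:scatter} makes up for the fact that not every pair of non-adjacent vertices can be separated.

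\begin{theorem}\label{thm:robust}
For every $k\in\NN$, there exists $c\in\NN$ such that every tame graph $G$ with $\ta(G)>c$ has an induced subgraph which admits a $k$-robust weight function.
\end{theorem}

\begin{proof}
Let $L=5t+1$. Take $m,s_1$ from Lemma~\ref{lem:scatter}, for $2k+1$ vertices and distance $2L$. Take $s_2$ from Theorem~\ref{thm:cutset}. Let $s=s_1+s_2$ and $c=5(m+ks)$. Suppose that no induced subgraph of $G$ admits a $k$-robust weight function.

By Lemma~\ref{lem:sep-ta}, there is a weight function $w$ on $G$ with no balanced separator of stability number at most $m+ks$. The notation $D(\cdot)$ refers to $w$. Call a vertex $v$ a \emph{hub} if $N[v]$ meets $D(R)$ for every $R$ with $\alpha(R)\le s$, and let $Y$ be the set of hubs.

\clm{\label{c:hubs}We have $\alpha(Y)\ge m$.}

Suppose not. Then $w(G\setminus Y)>1/2$. The restriction of $w$ to $G\setminus Y$, once rescaled, is not $k$-robust. So there is a set $Z$ of at most $k$ vertices, none of them a hub, such that every component of $G\setminus(Y\cup N[Z])$ has weight at most $1/2$. For $z\in Z$, choose $R_z$ with $\alpha(R_z)\le s$ and $N[z]\cap D(R_z)=\emptyset$. Then $D(Y\cup\bigcup_{z\in Z}R_z)$ is a connected set of weight more than $1/2$ disjoint from $Y\cup N[Z]$, a contradiction. This proves \eqref{c:hubs}.

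\medskip
By \eqref{c:hubs} and Lemma~\ref{lem:scatter}, there are a set $R_1$ with $\alpha(R_1)\le s_1$ and a set $I$ of $2k+1$ hubs which are pairwise at distance more than $2L$ in $G'=G\setminus R_1$. The uniform weight function on $I$ is not $k$-robust in $G'$. So there is $Z\subseteq V(G')$ with $|Z|\le k$ such that each component of $G'\setminus N_{G'}[Z]$ contains at most $k$ vertices of $I$.

Each vertex of $Z$ is within distance $L$ of at most one vertex of $I$ in $G'$. So at least $k+1$ vertices of $I$ are at distance more than $L$ from $Z$, and two of these, say $a$ and $b$, are separated by $N_{G'}[Z]$. By Theorem~\ref{thm:cutset}, some $R_2$ with $\alpha(R_2)\le s_2$ separates $a$ from $b$ in $G'$. But $a$ and $b$ are hubs outside $R_1\cup R_2$, so both belong to $D(R_1\cup R_2)$, a contradiction.
\end{proof}

\section{Layers}\label{sec:layers}

In this section we deal with large cliques. We use iterated breadth-first layering, which goes back to Klein, Plotkin and Rao \cite{KPR}. For graphs with no $K_{h,h}$ induced minor, Chudnovsky, Codsi, Ajaykrishnan and Lokshtanov \cite{CCAL} obtained a colouring with boundedly many colours whose monochromatic components lie in balls of radius four. We need, roughly, to bring the radius down to one. To this end we delete a few closed neighbourhoods between consecutive layerings, in the manner of the splitter game of Grohe, Kreutzer and Siebertz \cite{GKS}.

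\begin{theorem}\label{thm:layers}
There exists $p\in\NN$ such that for every $g\in\NN$, there exists $k\in\NN$ with the following property. If a connected tame graph $G$ admits a $k$-robust weight function, then there is a partition $\PP$ of $V(G)$ into connected sets such that $\tw(G/\PP)\ge g$ and every clique of $G$ meets at most $p$ parts.
\end{theorem}

\begin{proof}
Let $m=4t+6+4h^2$. By Ramsey's theorem, choose $n\ge m$ such that whenever the $3$-subsets and the $4$-subsets of $\{1,\dots,n\}$ are coloured with eight colours, some $m$-subset is monochromatic for both colourings. Let $p=2^{n+2}$, $s=(n+2)^2$ and $k=gs$. Fix a $k$-robust weight function, and write $D[Z]=D(N[Z])$ when $|Z|\le k$.

\clm{\label{c:anchor}There is a non-empty connected set $T$ with $|T|\le2t+2$ such that $T\subseteq D[P]$ for every non-empty connected set $P$ with $|P|\le2t$ which is anticomplete to $T$.}

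Choose a non-empty connected set $P_0$ with $|P_0|\le2t$ so that $|D[P_0]|$ is minimum. Since $G$ is connected, there is an edge $xx'$ with $x\in N(P_0)$ and $x'\in D[P_0]$. Let $T=P_0\cup\{x,x'\}$. Suppose that $P$ violates the claim. Then $T$ lies in a component of $G\setminus N[P]$ other than $D[P]$, and so is anticomplete to $D[P]$. Thus $D[P]$ misses $N[P_0]$ and $x'$, and so $D[P]\subsetneq D[P_0]$, a contradiction. This proves \eqref{c:anchor}.

\medskip
We construct $\PP$ recursively. To \emph{split} a connected set $Y$ from a non-empty connected subset $L_0$, let $L_j$ be the set of vertices at distance $j$ from $L_0$ in $G[Y]$. We declare $L_0\cup L_1$ to be a part of $\PP$. For $j\ge2$, we call each component $X$ of $L_j$ a \emph{piece}. With $X$ we associate the connected set $A=L_0\cup\dots\cup L_{j-2}$, and a map $\pi:X\to L_{j-1}$ which sends each vertex to one of its neighbours. Note that $A$ is anticomplete to $X$, and that each vertex $\pi(x)$ lies outside $A\cup X$ and has a neighbour in $A$.

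First split $V(G)$ from $T$; the resulting pieces have \emph{depth} $0$. Now let $X_i$ be a piece of depth $i\le n$. Let $X_0\supseteq\dots\supseteq X_i$ be the pieces containing it, with associated sets $A_j$ and maps $\pi_j$, and with vertices $c_j\in X_j$ already chosen for $j<i$. Choose any $c_i\in X_i$, and let
\[
Z_i=\{c_j:0\le j\le i\}\cup\{\pi_j(c_l):0\le j\le l\le i\}.
\]
Then $|Z_i|\le s$. Declare each component of $X_i\setminus D[Z_i]$ to be a part of $\PP$. Split each component of $X_i\cap D[Z_i]$ from one of its vertices; the resulting pieces have depth $i+1$.

\clm{\label{c:depth}No piece has depth $n$.}

Suppose that $X_0\supseteq\dots\supseteq X_n$ are nested pieces, and write $y_{i,j}=\pi_i(c_j)$ for $i<j$. The construction gives the following.
\begin{itemize}
\item For $i<j$, the sets $X_j$, $A_j$ and $\pi_j(X_j)$ are contained in $X_i\cap D[Z_i]$. They are therefore anticomplete to $A_i\cup Z_i$.
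\item In particular, the sets $A_i$ are pairwise anticomplete, and the vertices $c_i$ form a stable set. Moreover, $y_{i,j}$ is non-adjacent to $c_l$ and to $y_{l,l'}$ whenever $j<l$.
\item The vertex $y_{i,j}$ is adjacent to $c_j$, has a neighbour in $A_i$, and is not in $A_i\cup X_i$.
\end{itemize}
It follows that the vertices $y_{i,j}$ are distinct, and that none of them lies in any set $A_l$.

For $1\le i<j<l<l'\le n$, call $y_{i,l'},y_{j,l}$ a \emph{nested} pair, and $y_{i,l},y_{j,l'}$ an \emph{overlapping} pair. For $1\le i<j<l\le n$, call $y_{i,j},y_{i,l}$ a \emph{row} pair, $y_{i,l},y_{j,l}$ a \emph{column} pair, and $y_{i,l},c_j$ an \emph{inner} pair. By the choice of $n$, there are $m$ indices on which, for each of the five types, either all pairs are adjacent or none is. We keep only these indices and the index $0$, and rename them $0,1,\dots,m$ in order. There are four cases.

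\smallskip
\emph{Nested pairs are adjacent and overlapping pairs are not.} Then $\{y_{i,3h+i}:1\le i\le h\}$ and $\{y_{h+i,2h+i}:1\le i\le h\}$ are the two sides of an induced $K_{h,h}$, a contradiction.

\smallskip
\emph{Overlapping pairs are adjacent and nested pairs are not.} Then the same holds for $\{y_{i,3h+1-i}:1\le i\le h\}$ and $\{y_{h+i,4h+1-i}:1\le i\le h\}$.

\smallskip
\emph{Neither type is adjacent.} Inner pairs are then non-adjacent, as otherwise $\{y_{i,2h+i}:1\le i\le h\}$ and $\{c_{h+1},\dots,c_{2h}\}$ would form an induced $K_{h,h}$. Let $q=2h^2$, and consider the indices $1\le i\le q<j\le2q$. Two of the vertices $y_{i,j}$ can be adjacent only if they form a row pair or a column pair, and $y_{i,j}$ is non-adjacent to $c_{j'}$ for $j'\ne j$ in this range.
\begin{itemize}
\item If row pairs are non-adjacent, then the sets $A_i$ and the sets $\{c_j,y_{1,j},\dots,y_{q,j}\}$ form a $K_{q,q}$ induced minor.
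\item If row pairs are adjacent and column pairs are not, then the cliques $\{y_{i,q+1},\dots,y_{i,2q}\}$ and the vertices $c_j$ form a $K_{q,q}$ induced minor.
\item If both types are adjacent, then the vertices $y_{i,j}$ induce the line graph of $K_{q,q}$. This contains the line graph of the graph obtained from $K_{h,h}$ by subdividing each edge once. In the latter line graph, the cliques at the $2h$ original vertices form a $K_{h,h}$ induced minor.
\end{itemize}
Each alternative contradicts tameness.

\smallskip
\emph{Both types are adjacent.} Let $v_i=y_{2i,2i+3}$ for $1\le i\le2t+1$. Then $v_1v_2\cdots v_{2t+1}$ is a path, and $y_{1,4t+6}$ is adjacent to all of its vertices. Let $Q=v_2\cdots v_{2t+1}$, so that $Q^*=\{v_3,\dots,v_{2t}\}$. The connected set $A_0\cup\{y_{0,5},c_5,v_1\}$ is contained in $A_0\cup Z_5$, and so is anticomplete to $Q^*$. It contains $T$, so by \eqref{c:anchor} it lies in $D[Q^*]$. On the other hand, $Q^*\subseteq Z_{4t+3}$, and so $c_{4t+5}\in D[Z_{4t+3}]\subseteq D[Q^*]$. Thus $D[Q^*]$ contains the neighbour $v_1$ of one end of $Q$ and the neighbour $c_{4t+5}$ of the other end. This contradicts Lemma~\ref{lem:fan}, and proves \eqref{c:depth}.

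\medskip
By \eqref{c:depth}, $\PP$ is a partition of $V(G)$ into connected sets. A clique meets at most one component of any set, and at most two layers of any split. Hence it meets at most $2^{i+1}$ pieces of depth $i$, and at most two of the parts declared while processing each of them. So it meets at most $1+\sum_{i<n}2^{i+2}\le p$ parts.

Finally, every part is disjoint from $D[Z]$ for some $Z$ with $|Z|\le s$: we may take $Z=L_0$ or $Z=Z_i$, according to how the part was declared. So any union of at most $g$ parts is disjoint from $D[Z]$ for some $Z$ with $|Z|\le k$, and is not a balanced separator. By Lemma~\ref{lem:quotient}, $\tw(G/\PP)\ge g$.
\end{proof}

\section{Putting everything together}\label{sec:final}

We need three known results.

\begin{theorem}[Robertson and Seymour \cite{RS}]\label{thm:grid}
For every $r\in\NN$, there exists $g\in\NN$ such that every graph of treewidth at least $g$ has a subgraph of maximum degree at most three and treewidth at least $r$.
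\end{theorem}

\begin{theorem}[K\"uhn and Osthus \cite{KO}]\label{thm:KO}
For every graph $H$ and every $s\in\NN$, there exists $d\in\NN$ such that every graph of average degree more than $d$ has $K_{s,s}$ as a subgraph or contains an induced subdivision of $H$.
\end{theorem}

\begin{theorem}[Korhonen \cite{Korhonen}]\label{thm:korhonen}
For all $t,\Delta\in\NN$, there exists $r\in\NN$ such that every graph of maximum degree at most $\Delta$ and treewidth at least $r$ contains a subdivision of $W_{t\times t}$ or the line graph of such a subdivision.
\end{theorem}

The next lemma is the contraction argument of \cite{Korhonen}. Its repeated use on star forests, as in Lemma~\ref{lem:stars}, follows Bonnet, Hodor, Korhonen and Masa\v{r}\'ik \cite{BHKM}.

\begin{lemma}\label{lem:sparsify}
Let $r$ and $g$ be as in Theorem~\ref{thm:grid}. Let $\PP$ be a partition of $V(G)$ into connected sets, each with a specified root, such that $\tw(G/\PP)\ge g$. Then $G$ has an induced subgraph of treewidth at least $r$ which meets each part $X$ in a union of at most three shortest paths of $G[X]$ starting at the root.
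\end{lemma}

\begin{proof}
Take a subgraph $H$ of $G/\PP$ as in Theorem~\ref{thm:grid}, and represent each edge of $H$ by an edge of $G$. Each part contains at most three ends of these edges. Connect each end to the root of its part by a shortest path within the part. The subgraph of $G$ induced by all these paths has the non-trivial components of $H$ as a minor, and so has treewidth at least $r$.
\end{proof}

\begin{lemma}\label{lem:stars}
For all $r,\omega\in\NN$, there exists $r'\in\NN$ with the following property. Let $G$ be tame, with $\omega(G)\le\omega$ and $\tw(G)\ge r'$, and let $F$ be a subgraph of $G$ whose components are stars. Then $G$ has an induced subgraph of treewidth at least $r$ in which each vertex is incident with at most three edges of $F$.
\end{lemma}

\begin{proof}
Take $g$ from Theorem~\ref{thm:grid}, take $c$ from Theorem~\ref{thm:robust} with $k=g$, and let $r'=(\omega+1)^c$. By $(*)$, we have $\ta(G)>c$. So some induced subgraph $G'$ of $G$ admits a $g$-robust weight function.

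The edges of $F$ within $G'$ partition $V(G')$ into stars, some of which may be single vertices. Let $\PP$ be this partition, with the centers as roots. A union of at most $g$ parts lies in the closed neighbourhood of their roots, and so is not a balanced separator. By Lemma~\ref{lem:quotient}, $\tw(G'/\PP)\ge g$. Lemma~\ref{lem:sparsify} now gives an induced subgraph of treewidth at least $r$ which retains at most three leaves of each star.
\end{proof}

We can now prove Theorem~\ref{thm:tame}, and with it Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Take $p$ from Theorem~\ref{thm:layers}, and let $\omega=6p$. A tame graph contains neither $K_{h,h}$ nor a subdivision of it. If its clique number is at most $\omega$, then by Ramsey's theorem it has no $K_{s,s}$ subgraph, for some constant $s$. By Theorem~\ref{thm:KO}, there is a constant $d$ such that all these graphs are $d$-degenerate. The edge set of each of them is therefore a union of $d$ forests, and so of $2d$ forests whose components are stars.

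Take $r_0$ from Theorem~\ref{thm:korhonen} with $\Delta=6d$. For $1\le i\le2d$, let $r_i$ be the value of $r'$ in Lemma~\ref{lem:stars} for $r_{i-1}$ and $\omega$. Take $g$ from Theorem~\ref{thm:grid} for $r_{2d}$, then $k$ from Theorem~\ref{thm:layers}, and finally $c$ from Theorem~\ref{thm:robust}.

Let $G$ be tame with $\ta(G)>c$. By Theorem~\ref{thm:robust}, some induced subgraph $G_1$ admits a $k$-robust weight function. Passing to the component of weight more than $1/2$ and rescaling, we may assume that $G_1$ is connected. Apply Theorem~\ref{thm:layers} to $G_1$, and then Lemma~\ref{lem:sparsify} with arbitrary roots. We obtain an induced subgraph $G_2$ with $\tw(G_2)\ge r_{2d}$. A clique of $G_2$ meets at most $p$ parts, and has at most six vertices in each. Hence $\omega(G_2)\le\omega$.

Cover the edges of $G_2$ by $2d$ forests whose components are stars, and apply Lemma~\ref{lem:stars} to each of them in turn. The result is an induced subgraph of treewidth at least $r_0$ and maximum degree at most $6d$. By Theorem~\ref{thm:korhonen}, it contains a subdivision of $W_{t\times t}$ or the line graph of such a subdivision.
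\end{proof}

We finish with a quantitative form of Theorem~\ref{thm:old}. Complete graphs show that it is optimal up to the constant.

\begin{corollary}\label{cor:linear}
For every $s\in\NN$, there exists $c'\in\NN$ such that every clock-free graph $G$ containing no subdivision of $W_{s\times s}$ and no line graph of such a subdivision satisfies $\tw(G)\le c'\omega(G)$.
\end{corollary}

\begin{proof}
The graph $K_{2,3}$ is a clock, so Corollary~\ref{cor:clock} gives $\ta(G)\le c$ for some $c$ depending only on $s$. The treewidth of $G$ is attained by an induced subgraph with no clique cutset, so we may assume that $G$ has none. A clock-free graph with no clique cutset is diamond-free \cite{V} (see \cite[Section~3]{XIV}), and so every neighbourhood in $G$ is a union of pairwise anticomplete cliques. A bag of stability number at most $c$ is dominated by at most $c$ of its vertices, and the closed neighbourhood of each of them within the bag is a union of at most $c$ cliques. So the bag has at most $c^2\omega(G)$ vertices.
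\end{proof}

\end{document}
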